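\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\title[Almost everywhere summability of eigenfunction expansions]{Almost everywhere summability of eigenfunction expansions in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Riesz means of $L^p$-functions, $1\le p<2$, on closed Riemannian manifolds of dimension two and three are studied. We determine, up to the endpoint, the order which guarantees almost everywhere convergence for every smooth metric. With $\theta=\frac1p-\frac12$, it is $\max\{\frac54\theta,2\theta-\frac16\}$ for surfaces and $3\theta$ for three-manifolds. For integrable functions this gives $\frac56$ and $\frac32$, so orders above Bochner's critical index need not suffice. The examples resemble a frequency-dependent form of Kakeya compression for homogeneous phase functions.
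\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n$, and let $P=\sqrt{-\Delta_g}$. We study the Riesz means and their maximal function
\begin{equation*}
S^\delta_\lambda f=\big(1-P^2/\lambda^2\big)_+^\delta f,\qquad S_*^\delta f=\sup_{\lambda>0}|S_\lambda^\delta f|.
\end{equation*}
The question is for which orders $\delta$ one has
\begin{equation}\label{eq:ae}
\lim_{\lambda\to\infty}S_\lambda^\delta f=f\quad\text{almost everywhere, for all } f\in L^p(M).
\end{equation}
For $p\ge2$ every $\delta>0$ works. We therefore suppose throughout that
\begin{equation*}
1\le p<2,\qquad \theta=\frac1p-\frac12.
\end{equation*}

On the flat torus, Stein \cite{Stein1958} proved \eqref{eq:ae} for $\delta>(n-1)\theta$, which for $p=1$ is Bochner's critical index. Bonami--Clerc \cite{BonamiClerc1973} obtained the same range on spheres. In $\R^n$, Tao \cite{Tao1998} showed that $\delta\ge\frac{2n-1}{2p}-\frac n2$ is necessary and conjectured that this is the correct threshold when it is positive; see \cite{Tao2002,GanWu2024,LiWu2024} for progress.

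The problem for arbitrary metrics goes back to H\"ormander \cite{Hoermander1968,Hoermander1969}, whose results give \eqref{eq:ae} for $\delta>2(n-1)\theta$. Heat kernel bounds lead to the range $\delta>n\theta$; see Alexopoulos--Lohou\'e \cite{AlexopoulosLohoue1994} and Chen--Lee--Sikora--Yan \cite[Section~3]{CLSY2020}. As far as we know, no better range was available for general surfaces or three-manifolds, and none was known on which Stein's range fails. We close this gap in both dimensions. Let
\begin{equation*}
\delta_n(p)=\begin{cases}\max\{\frac54\theta,\;2\theta-\frac16\},& n=2,\\ 3\theta,& n=3.\end{cases}
\end{equation*}

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\in\{2,3\}$.
\begin{itemize}
\item[(i)] For every smooth metric on $M$, \eqref{eq:ae} holds if $1\le p<2$ and $\delta>\delta_n(p)$.
\item[(ii)] There is a smooth metric on $M$ such that, for all $1\le p<2$ and $0\le\delta<\delta_n(p)$, some $f\in L^p(M)$ satisfies $\limsup_{\lambda\to\infty}|S^\delta_\lambda f|=\infty$ on a set of positive measure.
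\end{itemize}
\end{theorem}

On surfaces the threshold lies strictly between Stein's exponent $\theta$ and H\"ormander's exponent $2\theta$, and it changes slope at $p=\frac{18}{13}$. We do not decide the endpoint $\delta=\delta_n(p)$.

\medskip

The construction for (ii) resembles Schippa's example of \emph{Kakeya compression} for homogeneous phases \cite[Section~2]{Schippa2021}, which follows constructions of Bourgain \cite{Bourgain1991} and Guth--Hickman--Iliopoulou \cite{GHI2019}; see Minicozzi--Sogge \cite{MinicozziSogge1997} for Riemannian examples. In \cite{Schippa2021} the phase contains a path of matrices which the curvature hypothesis only requires to be increasing. This freedom is used to steer wave packets into a small set. Our phases
\begin{equation}\label{eq:model}
\mu t+x\cdot\omega-\frac{\langle G(t,x)\omega,\omega\rangle}{2\mu}
\end{equation}
have the same form and the same freedom, with the radial variable $\mu$ being the spectral parameter. The polynomial partitioning of \cite{Schippa2021} is not needed.

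As in Tao's example \cite{Tao1998}, $S_*^\delta f$ is large if different frequencies of $f$ are compressed into \emph{disjoint} sets. We have to achieve this even when $f$ is almost a point mass, although geodesics do not depend on the frequency. For this purpose the waves are sent many times through one loop, which runs along a hyperbolic closed geodesic and returns through a handle. For a suitable $G$, each circuit acts as a Fourier transform, and a small change of the metric in the handle adds a prescribed phase factor. From these two operations we build a diffraction grating with almost $\lambda^{2/3}$ steps, while the metric varies only on the scale $\lambda^{-o(1)}$.

Several ideas are borrowed. Perturbing along a homoclinic connection to compose prescribed maps is a method of Turaev \cite{Turaev2003} and Gonchenko--Turaev--Shilnikov \cite{GTS2007}. The operations on digits in Section~\ref{section:Separation} are modelled on the quantized baker's map \cite{BalazsVoros1989} and on Moore's generalized shifts \cite{Moore1990}. The grating itself is Michelson's echelon \cite{Michelson1898}.

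The two dimensions differ because a Gaussian beam at frequency $\lambda$ has volume $\lambda^{-(n-1)/2}$. A three-manifold has just enough room for $\lambda$ disjoint beams. On a surface one must either use only $\lambda^{1/2}$ frequencies or focus the waves on shorter tubes. These two options give the two terms in $\delta_2(p)$. Part (i) shows, by two applications of Sogge's $L^6$-estimate \cite{Sogge1988}, that nothing else is better.

\medskip

\emph{Outline of the paper:} Section~\ref{section:Compression} states the compression result and derives Theorem~\ref{thm:main}(ii) from it. The metric and the parameters are introduced in Section~\ref{section:Preliminaries}. In Section~\ref{section:Propagation} we follow a wave once around the loop, and in Section~\ref{section:Separation} we construct the grating. These are combined in Section~\ref{section:Iteration}. Theorem~\ref{thm:main}(i) is proved in Section~\ref{section:Upper}.

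\medskip

\textbf{Basic Notations:}
\begin{itemize}
\item We set $d=n-1$, and $G[\xi]=\langle G\xi,\xi\rangle$ for a symmetric matrix $G$.
\item For $\mu\ge1$ let $H_\mu=(-\Delta_g-\mu^2)/(2\mu)$ and $U(\tau)=e^{-i\tau H_\mu}$.
\item For $u$ on $\R^d$ and $r>0$ let $D_ru(x)=r^{-d/2}u(x/r)$.
\item $O(\lambda^{-\infty})$ means $O_N(\lambda^{-N})$ for every $N$.
\end{itemize}

\section{Kakeya compression}\label{section:Compression}

There are three examples. In each, $\alpha_0$ is the aperture of the initial wave, $B=\lambda\alpha_0^2$ is its spectral width, and $\alpha$ is the aperture of the final waves. With a small parameter $\gamma>0$ we take
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c}
\text{Case}&n&\alpha_0&\alpha&N\\ \hline
\mathrm{I}&2&\lambda^{-1/4}&\lambda^{-1/2-2\gamma}&\lambda\alpha\\
\mathrm{II}&2&\lambda^{-\gamma}&\lambda^{-1/3-4\gamma}&\lambda^2\alpha^3\\
\mathrm{III}&3&\lambda^{-\gamma}&\lambda^{-1/2-2\gamma}&\lambda^2\alpha^2
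\end{array}
\end{equation}

\begin{proposition}\label{prop:compression}
There are a smooth metric on $M$ and $c>0$ with the following property. For each case of dimension $n$, along a sequence of parameters with $\gamma\to0$ and $\lambda\to\infty$, there are $f\in C^\infty(M)$ and at most $N$ triples $(\mu_k,m_k,v_k)$, with $\mu_k\in[\lambda,2\lambda]$ and $v_k\in C^\infty(M)$, such that:
\begin{itemize}
\item[(a)] $\|f\|_p\le\lambda^\gamma B^{1/2}\big(B(\lambda\alpha_0)^d\big)^{-\theta}$ for $1\le p<2$;
\item[(b)] $m_k\in C_c^\infty(-\lambda^\gamma,\lambda^\gamma)$ and $\|m_k\|_{C^4}\le\lambda^\gamma$;
\item[(c)] the errors $e_k=m_k(H_{\mu_k})f-v_k$ satisfy $\max_k\|e_k\|_2\to0$ and $\|H_{\mu_k}e_k\|_2\le c^{-1}$;
\item[(d)] $\max_k|v_k|\ge c(\lambda\alpha)^{d/2}$ on a set of measure at least $c$.
\end{itemize}
\end{proposition}

We recall the spectral cluster estimates \cite{Sogge1988}:
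\begin{equation}\label{eq:sogge}
\|1_{[l,l+1)}(P)\|_{L^2\to L^q}\lesssim(1+l)^{n(\frac12-\frac1q)-\frac12},\qquad \tfrac{2(n+1)}{n-1}\le q\le\infty.
\end{equation}
For $n=2$ and $1\le R\le\mu$, summing over $l$ by the Cauchy--Schwarz inequality with the weights $R+|l-\mu|$ gives
\begin{equation}\label{eq:quasimode}
\|u\|_6\lesssim\mu^{1/6}\big(R^{1/2}\|u\|_2+R^{-1/2}\|(P-\mu)u\|_2\big).
\end{equation}
Note that $\|(P-\mu)u\|_2\le2\|H_\mu u\|_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Riesz means of higher order are averages of those of lower order, so we may suppose $0<\delta<\delta_n(p)$. In Cases I and III, (c) gives
\[
\big\|\max_k|e_k|\big\|_2=o(N^{1/2})=o\big((\lambda\alpha)^{d/2}\big).
\]
In Case II, (c) and \eqref{eq:quasimode}, with $R\to\infty$ slowly, give
\[
\big\|\max_k|e_k|\big\|_6=o(N^{1/6}\lambda^{1/6})=o\big((\lambda\alpha)^{1/2}\big).
\]
By (d) and Chebyshev's inequality, eventually $\max_k|m_k(H_{\mu_k})f|\ge\frac c2(\lambda\alpha)^{d/2}$ on a set $E$ of measure at least $c/2$.

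Let $\tilde m_k$ be the Weyl derivative of $m_k$ of order $1+\delta$, normalized so that $m_k(s)=\int(r-s)_+^\delta\tilde m_k(r)\,dr$. It is a constant multiple of $\int_r^\infty(s-r)^{2-\delta}m_k^{(4)}(s)\,ds$ and vanishes for $r\ge\lambda^\gamma$. Integrating by parts when $r<-2\lambda^\gamma$, we find $\|\tilde m_k\|_1\lesssim_\delta\lambda^{C\gamma}$. Moreover,
\[
(r-H_\mu)_+^\delta=(R^2/2\mu)^\delta S_R^\delta\quad\text{if }R^2=\mu^2+2\mu r>0,
\]
and the left side vanishes otherwise. Hence $|m_k(H_{\mu_k})f|\lesssim_\delta\lambda^{\delta+C\gamma}S_*^\delta f$. Together with (a) this shows that on $E$
\[
\frac{S_*^\delta f}{\|f\|_p}\gtrsim\lambda^{-\delta-C\gamma}(\lambda\alpha)^{d/2}B^{-1/2}\big(B(\lambda\alpha_0)^d\big)^\theta
=\lambda^{-\delta-O(\gamma)}\begin{cases}\lambda^{5\theta/4},&\text{Case I},\\ \lambda^{2\theta-1/6},&\text{Case II},\\ \lambda^{3\theta},&\text{Case III}.\end{cases}
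\]
In one of the cases of dimension $n$ the right side tends to infinity. Thus $S^\delta_*$ is not continuous in measure at $0\in L^p$. By Banach's continuity principle, $S_*^\delta f=\infty$ on a set of positive measure for some $f\in L^p$. Since $S^\delta_\lambda f$ is uniformly bounded for bounded $\lambda$, the claim follows.
\end{proof}

\section{Preliminaries}\label{section:Preliminaries}

\subsection{The metric}
Write the points of hyperbolic space $\mathbb H^n$ as $z=(z',y)\in\R^d\times(0,\infty)$. For $b\in\R^d$ the Busemann function
\[
\beta_b(z)=\log\frac{|z'-b|^2+y^2}{y}
\]
satisfies $|\nabla\beta_b|=1$ and $\Delta\beta_b=d$. We use two coordinate systems:
\begin{itemize}
\item the \emph{incoming} coordinates $(x,e^t)=z$, with metric $dt^2+e^{-2t}|dx|^2$;
\item the \emph{outgoing} coordinates $(x,e^{-t})=z/|z|^2$, with metric $dt^2+e^{2t}|dx|^2$.
\end{itemize}
They have the same orientation. In the outgoing coordinates
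\begin{equation}\label{eq:busemann}
\beta_b=t+\log\big(1-2b\cdot x+|b|^2(|x|^2+e^{-2t})\big)=t-2b\cdot x+q(t,x)[b]+O(|b|^3),
\end{equation}
where $q(t,x)=(|x|^2+e^{-2t})I-2x\otimes x$.

The quotient $\mathbb H^n/(z\sim100z)$ is diffeomorphic to $\mathbb S^1\times\R^d$, so we may regard it as an open subset of $M$. We keep the hyperbolic metric on the \emph{tube} $\{|z'|\le y/4\}$ around its closed geodesic. Fix $x_*\in\R^d$ with $|x_*|=\frac1{20}$, and let $T=10$. Below, $X\subseteq B(0,\frac1{16})$ is a sufficiently small closed ball centred at $x_*$.

\emph{The handle.} The outgoing ray $x=x_*$ at $t=\log10$ and the incoming ray $x=x_*$ at $t=-\log10$ both satisfy $|z'|=y/2$. Their segments in $\{y/4\le|z'|\le y/2\}$ are disjoint in the quotient. Join them by a smooth embedded arc outside the tube. Interpolating the normal frames along the arc, we obtain coordinates $(t,x)\in[-1,T+1]\times X$ such that $(x,t)$ are outgoing for $t\le\log10$ and $(x,t-T)$ are incoming for $t\ge T-\log10$. Overlaps of the two ends inside the tube play no role.

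Choose a smooth symmetric matrix function $G(t,x)$, with $\partial_tG$ positive definite, such that
\begin{equation}\label{eq:G}
G(t,x)=\begin{cases}-\frac12q(t,x),&t\le\log10,\\ (t-5)I,&t\text{ near }5,\\ \frac12e^{2(t-T)}I,&t\ge T-\log10.\end{cases}
\end{equation}
This is possible because $q(\log10,x)\ge(\frac1{100}-|x|^2)I>0$. Put $g_t=(\partial_tG)^{-1}$. Then $dt^2+g_t$ is the hyperbolic metric at both ends. Let $\kappa(t)$ be smooth, even about $t=5$, of integral one, and supported where $G=(t-5)I$. For $V\in C_c^\infty(\operatorname{int}X)$ with $|\kappa V|\le\frac12$, we give the handle the metric
\begin{equation}\label{eq:metric}
\big(1+\kappa(t)V(x)\big)^2dt^2+\big(1+\kappa(t)V(x)\big)g_t.
\end{equation}

\emph{The source.} Take a coordinate ball away from the tube and the handle, and give it the Euclidean metric of $\{v\in\R^n:|v|\le1\}$. Join a radius of this ball to the incoming ray $x=-x_*$ by an arc which avoids the tube and the handle. As before we obtain coordinates $(t,x)\in(-T,1]\times(-X)$. They are incoming for $t\ge-\log10$, and in the ball they are polar coordinates with $t=|v|-T$. On this strip we use any metric $dt^2+g_t'$ which matches the metrics at its ends.

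We extend the resulting metric smoothly to $M$. Only $V$ remains to be chosen.

\subsection{Overview of parameters}
Until the last step of the construction, $\gamma$ is fixed and small, with $1/\gamma\in12\N$.
\begin{itemize}
\item $K\to\infty$ runs through the powers of $100$. We set
\[
\sigma=K^{10},\qquad\lambda=\sigma^{1/\gamma^2},\qquad\rho=K^{-4},\qquad\bar A=\lambda^{-1/3-\gamma}.
\]
Then $\lambda^{1/12}$ and $\lambda^\gamma$ are powers of $K$. We always have $\mu\in[\lambda,2\lambda]$.
\item $C$ denotes constants independent of $\gamma$. Implicit constants may depend on $\gamma$.
\item We write $r\in S(\epsilon)$ if $|\partial^\nu r|\lesssim_\nu\epsilon\sigma^{|\nu|}$ for all derivatives in $(t,x)$. We call $r$ \emph{negligible} if $r\in S(\lambda^{-\gamma}\sigma^C)$. In particular, $\mu\cdot S(\bar A^3\sigma^C)$ is negligible.
\item A number $A$ is \emph{admissible} if $A\in100^{-\N}$ and $\lambda^{-1+\gamma}\le A\le\bar A$.
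\item A pair $(W,Z)$ of a real function and a compact set in $\R^d$ is \emph{admissible} if $W\in S(\lambda^{-\gamma})$ and, on the $3/\sigma$-neighbourhood of $Z$, $\nabla W\in S(\bar A)$.
\item A function $u$ is \emph{concentrated} in $Z$ if $\|u\|_{L^2(Z^c)}=o(1)$. We write $u\equiv u'$ if $\|u-e^{i\vartheta}u'\|_2=o(1)$ for some real constant $\vartheta$.
\end{itemize}
All estimates are uniform in $\mu$ and in the values of $V$ outside the sets where it is specified.

\subsection{Wave packets and $L^2$-estimates}
Approximate solutions will be compared with the unitary group $U(\tau)$ by Duhamel's formula and the identity
\begin{equation}\label{eq:wkb}
(i\partial_\tau-H_\mu)(e^{i\mu\phi}r)=e^{i\mu\phi}\Big(\frac\mu2(1-|\nabla\phi|^2)r+i\big(\partial_\tau+\nabla\phi\cdot\nabla+\tfrac12\Delta\phi\big)r+\frac{\Delta r}{2\mu}\Big).
\end{equation}

Fix $0\le\psi\in C_c^\infty(-\frac1{10},\frac1{10})$, equal to one on $[-\frac1{20},\frac1{20}]$. Fix a cutoff $\Theta$ which equals one on $\{|z'|\le y/5,\ |\log y|\le1\}$ and is supported in $\{|z'|<y/4,\ |\log y|<2\}$. Every dilate of the latter set embeds in the tube. For $a\in L^2(\R^d)$ define
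\begin{align*}
\cP a(z)&=\Big(\frac{\mu}{i\pi}\Big)^{d/2}\Theta(z)\int_{|b|\le1/15}e^{(i\mu-d/2)\beta_b(z)}\psi(\beta_b(z))a(b)\,db,\\
\cF_Aa(x)&=\Big(\frac{\mu A}{i\pi}\Big)^{d/2}\int e^{-2i\mu Ax\cdot w}a(w)\,dw.
\end{align*}
The operator $\cF_A$ is unitary. Define $\xi=\xi(z,b)$ by
\begin{equation}\label{eq:xi}
(\xi,e^{-\beta_b(z)})=\frac{(z'-b,y)}{|z'-b|^2+y^2},\qquad\text{so that }\nabla_b\beta_b=-2\xi.
\end{equation}
The left side is a diffeomorphism in $z$, so $\partial_z\partial_b\beta_b$ has rank $d$. H\"ormander's $L^2$-estimate for non-degenerate phases \cite[Section~2.1]{Sogge2017} gives
\begin{equation}\label{eq:P}
\|\cP a\|_{L^2(M)}\le C\|a\|_2.
\end{equation}
The same holds with $\psi$ replaced by any of its derivatives.

\begin{lemma}\label{lem:L2}
Let $A$ be admissible, and let $r(t,x,w)$ be negligible uniformly in $|w|\le1$ and supported in a fixed bounded set. Suppose that, on the $(t,x)$-support of $r$ and for $|b|,|b'|\le\bar A$,
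\[
\phi(t,x;b)-\phi(t,x;b')=-2(b-b')\cdot(x+e)\quad\text{with }e\in S(\bar A).
\]
Then $a\mapsto(\mu A)^{d/2}\int_{|w|\le1} e^{i\mu\phi(t,x;Aw)}r(t,x,w)a(w)\,dw$ has norm $o(1)$ from $L^2$ to $L^2$.
\end{lemma}

\begin{proof}
Call the operator $\mathcal T$. Integration by parts in $x$ bounds the kernel of $\mathcal T^*\mathcal T$ by a constant times
\[
\lambda^{-2\gamma}\sigma^C(\mu A)^d(1+\mu A|w-w'|/\sigma)^{-d-1}.
\]
Schur's test concludes the proof.
\end{proof}

\section{Propagation of wave packets}\label{section:Propagation}

\subsection{Passage along the closed geodesic}
In this subsection and the next, $A$ is admissible and $\|a\|_2\le2$. We suppose that $a$ is concentrated in $B(0,\frac1{16})$ and that $\cF_Aa$ is concentrated in a compact set $Z\subseteq X$. Fix $\chi\in C_c^\infty(B(0,\frac1{15}))$, equal to one on $B(0,\frac1{16})$, and put
\[
a^\flat=\chi\,\cF_A^{-1}(1_Z\cF_Aa).
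\]
Then $\|a-a^\flat\|_2=o(1)$.

\begin{lemma}\label{lem:tube}
We have $U(\log\frac1A)\cP a\equiv\cP D_Aa$ and $\|H_\mu\cP D_Aa^\flat\|_2\le C+o(1)$. Moreover, $\cP D_Aa^\flat=O(\lambda^{-\infty})$ at points whose outgoing coordinate $x$ has distance at least $1/\sigma$ from $Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:P} we may replace $a$ by $a^\flat$. For $0\le\tau\le\log\frac1A$ let
\[
u(\tau,z)=\Big(\frac{\mu}{i\pi}\Big)^{d/2}\Theta(e^{-\tau}z)\int e^{(i\mu-d/2)\beta_w(z)}\psi(\beta_w(z)-\tau)a^\flat(w)\,dw.
\]
Since $\beta_w(e^\tau z)=\tau+\beta_{e^{-\tau}w}(z)$, we have $u(\tau,e^\tau z)=e^{i\mu\tau}\cP D_{e^{-\tau}}a^\flat(z)$. At the final time, dilation by $e^\tau$ is a deck transformation. Thus $u$ has the required initial and final values on $M$.

Consider $(i\partial_\tau-H_\mu)u$. By \eqref{eq:wkb}, the terms in which $\Theta$ is not differentiated amount to replacing $\psi$ by $(\psi''-\frac{d^2}4\psi)/2\mu$. They have norm $O(1/\mu)$ by \eqref{eq:P}.

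For the remaining terms, note that $a^\flat$ is a superposition, of polynomially bounded total mass, of the functions $\chi(w)e^{2i\mu A\bar x\cdot w}$ with $\bar x\in Z$. At the point $e^\tau z$, the $w$-gradient of the total phase is
\begin{equation}\label{eq:gradient}
2\mu e^{-\tau}\big(Ae^\tau\bar x-\xi(z,e^{-\tau}w)\big).
\end{equation}
If $|b|\le\frac1{15}$ and $|\xi|,|\beta_b|\le\frac1{10}$, then \eqref{eq:xi} gives $|z'|<y/5$ and $|\log y|<1$. Hence $|\xi|>\frac1{10}$ wherever the integrand and a derivative of $\Theta$ are both non-zero, whereas $|Ae^\tau\bar x|\le\frac1{16}$. Since $\mu e^{-\tau}\ge\lambda^\gamma$, these terms are $O(\lambda^{-\infty})$ by non-stationary phase. Duhamel's formula gives the first claim.

The second claim follows because $\|\partial_\tau u\|_2\le C+o(1)$ by the same estimates. Finally, at $\tau=\log\frac1A$ we have $\xi=x+O(A)$. So \eqref{eq:gradient} has size $\gtrsim\mu A/\sigma$ at the points in the third claim, and non-stationary phase applies again.
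\end{proof}

\subsection{Passage through the handle}
Let
\[
\mathcal K(t)=\int_{-\infty}^t\kappa,\qquad c_\kappa=\int(t-5)(\mathcal K^2)'(t)\,dt.
\]

\begin{lemma}\label{lem:handle}
Let $(W,Z)$ be admissible. Suppose that the $3/\sigma$-neighbourhood $Z'$ of $Z$ lies in $X$, and that $V=W-\frac12c_\kappa|\nabla W|^2$ on $Z'$. Then
\[
U(T)\cP D_Aa\equiv\cP\big(e^{i\mu W}\cF_Aa\big).
\]
\end{lemma}

\begin{proof}
\textbf{The phase function:} For $|b|\le\bar A$ and $x\in Z'$ put $\phi=t+\phi_1+\phi_2$, where
\[
\phi_1=-2b\cdot x+\mathcal K(t)V(x),\qquad\partial_t\phi_2=-\tfrac12\partial_tG[\nabla_x\phi_1],
\]
and $\phi_2=-2G[b]$ before the support of $\kappa$. There $\mu\phi$ is the phase \eqref{eq:model} with $\omega=-2\mu b$. We have $\nabla_x\phi_1\in S(\bar A)$ and $\phi_2\in S(\bar A^2)$. As $\phi_2$ is quadratic in $(b,\nabla V)$, the hypothesis of Lemma~\ref{lem:L2} holds. With $\mathcal N=1+\kappa V$, the metric \eqref{eq:metric} gives
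\begin{equation}\label{eq:eikonal}
|\nabla\phi|^2=\Big(1-\frac{\partial_tG[\nabla_x\phi_1]}{2\mathcal N}\Big)^2+\frac{\partial_tG[\nabla_x\phi_1+\nabla_x\phi_2]}{\mathcal N}\in1+S(\bar A^3\sigma^C).
\end{equation}

After the support of $\kappa$, integration by parts and the evenness of $\kappa$ yield
\[
\int^t\mathcal K\,\partial_tG=G,\qquad\int^t\mathcal K^2\,\partial_tG=G-c_\kappa I.
\]
Therefore $\phi_2=-\frac12G[\nabla V-2b]+\frac12c_\kappa|\nabla V|^2$ there. Put $\Sigma_b=W-2b\cdot x$ and $y=e^{t-T}$. By \eqref{eq:G} and the choice of $V$, for $|t-T|\le1$,
\begin{equation}\label{eq:exit}
\phi\in T+\log y+\Sigma_b-\tfrac14y^2|\nabla \Sigma_b|^2+S(\bar A^3\sigma^C).
\end{equation}

\textbf{The approximate solution:} Let $\zeta\in S(1)$ equal one on the $1/\sigma$-neighbourhood of $Z$ and vanish outside its $2/\sigma$-neighbourhood. Set
\[
u_b(\tau)=e^{i\mu\phi}\zeta(x)\psi(t-\tau)(\det g_t)^{-1/4},\qquad u(\tau)=\Big(\frac{\mu A}{i\pi}\Big)^{d/2}\int u_{Aw}(\tau)a^\flat(w)\,dw.
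\]
The amplitude of $u_b$ solves the transport equation for the phase $t$ and the metric with $V=0$. The actual phase and metric differ from these by $S(\lambda^{-\gamma})$. By \eqref{eq:wkb} and \eqref{eq:eikonal}, $(i\partial_\tau-H_\mu)u_b$ is therefore $e^{i\mu\phi}$ times a negligible function. Lemma~\ref{lem:L2} gives $U(T)u(0)\equiv u(T)$.

\textbf{Matching at both ends:} For $|t|\le1$ we have $\beta_b=\phi+O(|b|^3)$ and $\beta_b=t+O(|b|)$, with all derivatives, by \eqref{eq:busemann}. Also $(\det g_t)^{-1/4}=e^{-dt/2}$. Lemmas~\ref{lem:L2} and~\ref{lem:tube} give
\[
u(0)\equiv\zeta\,\cP D_Aa^\flat\equiv\cP D_Aa.
\]

At the other end we evaluate $\cP(\zeta e^{i\mu \Sigma_b})$ at $z=(x,y)$. The phase in the integration variable $b'$ is
\[
\log y+\log\big(1+|x-b'|^2/y^2\big)+\Sigma_b(b').
\]
On $\operatorname{supp}\zeta$ it is non-stationary for $|x-b'|\ge1/(10\sigma)$. In the remaining region it has one non-degenerate critical point $b'=x+O(\bar A)$, with Hessian $2y^{-2}I+S(\bar A\sigma)$ and critical value in
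\[
\log y+\Sigma_b(x)-\tfrac14y^2|\nabla \Sigma_b(x)|^2+S(\bar A^3\sigma^C).
\]
We rescale $b'-x$ by $\sigma$ and apply stationary phase with large parameter $\mu/\sigma^2$. The resulting amplitude is $y^{d/2}\psi(\log y)\zeta(x)$ up to a negligible function. Since $(\det g_t)^{-1/4}=y^{d/2}$, \eqref{eq:exit} shows that
\[
u_b(T)-e^{i\mu T}\cP(\zeta e^{i\mu \Sigma_b})=e^{i\mu\phi}r+O(\lambda^{-\infty}),
\]
with $r$ negligible and supported in $\{x\in Z'\}$. Integrating in $w$ and using Lemma~\ref{lem:L2}, we get $u(T)\equiv\cP(\zeta e^{i\mu W}\cF_Aa^\flat)$. The claim follows from \eqref{eq:P}.
\end{proof}

\subsection{The source}
Let $M_\mu(s)=2\int\psi(r-\frac12)e^{i\mu r}\cos(rs)\,dr$.

\begin{lemma}\label{lem:source}
Let $\lambda^{-1/4}\le\alpha_0\le\lambda^{-\gamma}$ and $B=\lambda\alpha_0^2$. Suppose that $a$ is supported in $B(-x_*,2K\alpha_0)$, that $\|a\|_2\le2$, and that $|\partial^\nu a|\lesssim\alpha_0^{-d/2}(\sigma/\alpha_0)^{|\nu|}$ for all $\nu$. Then there is $f\in C^\infty(M)$ such that
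\[
\|f\|_p\lesssim\sigma^CB^{1/2}\big(B(\lambda\alpha_0)^d\big)^{-\theta}
\]
and, whenever $|\mu-\lambda|\le B$,
\[
U(T-\tfrac12)M_\mu(P)f\equiv\cP a,\qquad\|H_\mu M_\mu(P)f\|_2\le C+o(1).
\]
\end{lemma}

\begin{proof}
On the source strip let $u(\tau)=e^{i\mu t}\psi(t-\tau)(\det g'_t)^{-1/4}a(x)$. By \eqref{eq:wkb}, $(i\partial_\tau-H_\mu)u$ has norm $O(\sigma^C/B)=o(1)$ for $\frac12-T\le\tau\le0$. Stationary phase as in Lemma~\ref{lem:handle}, with $\Sigma_b=0$, gives $u(0)\equiv\cP a$; each further term of the expansion gains a factor $\sigma^2/B$. In the Euclidean ball,
\begin{equation}\label{eq:spherical}
u(\tfrac12-T)\equiv|v|^{-d/2}e^{i\mu|v|}\psi(|v|-\tfrac12)\,\tilde a(v/|v|),
\end{equation}
where $\tilde a$ is $a$ in the angular variable, times a fixed smooth Jacobian factor.

Let $\chi_0\in C_c^\infty(-3,3)$ equal one on $[-2,2]$, and define $f$ on $\R^n$ by
\[
\hat f(\eta)=\lambda^{-d/2}\chi_0\big((|\eta|-\lambda)/B\big)\,\tilde a(\eta/|\eta|).
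\]
Then $\|f\|_2\lesssim B^{1/2}$. A derivative of $\hat f$ in the central direction of $\operatorname{supp}\tilde a$ costs $O(\sigma^2/B)$, and a perpendicular one costs $O(\sigma/(\lambda\alpha_0))$. Hence $f$ is $O(\lambda^{-\infty})$, with rapid decay, outside a box with one side $\sigma^3/B$ and $d$ sides $\sigma^3/(\lambda\alpha_0)$. We cut $f$ off to $|v|\le\frac1{10}$, and H\"older's inequality gives the $L^p$-bound.

By finite speed of propagation, $M_\mu(P)f$ is supported in the Euclidean ball and can be computed in $\R^n$. The bound for $H_\mu M_\mu(P)f$ follows from Plancherel's theorem. Carrying out the radial integration, we find that $M_\mu(P)f(v)$ is, up to $O(\lambda^{-\infty})$, a constant multiple of
\[
\lambda^{-d/2}\int_{\mathbb S^d}\partial_r^d\big(\psi(r-\tfrac12)e^{i\mu r}\big)\big|_{r=v\cdot\omega}\,\tilde a(\omega)\,d\omega.
\]
The only critical point in the support is $\omega=v/|v|$. Stationary phase and $\mu/\lambda\to1$ show that this is $\equiv$ a fixed positive multiple of \eqref{eq:spherical}. We normalize $f$ accordingly.
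\end{proof}

\section{Separation of frequencies}\label{section:Separation}

By Lemmas~\ref{lem:tube} and~\ref{lem:handle}, one circuit acts on the data as $e^{i\mu W}\cF_A$. In this section we work only with these operators on $L^2(\R^d)$.

\begin{definition}
A \emph{program} is a sequence $(A_j,W_j,Z_j)_{j=1}^J$, independent of $\mu$, such that $A_j$ and $(W_j,Z_j)$ are admissible, $Z_j\subseteq B(0,1/K)$, and $J$ depends only on $\gamma$. It \emph{carries $u_0$ to $u$ at frequency $\mu$} if each $u_j=e^{i\mu W_j}\cF_{A_j}u_{j-1}$ is concentrated in $Z_j$, and $u_J\equiv u$.
\end{definition}

Up to a constant factor, $\cF_A^{-1}$ is $\cF_A$ followed by a reflection. We may therefore use $\cF_A^{-1}$ in programs: we reflect the later $W_j$ and $Z_j$, and append $\cF_A^2$ if a reflection remains.

Fix $0\le\varphi\in C_c^\infty((0,1)^d)$ with $\|\varphi\|_2=1$. Let each of $\fp_1,\fp_2$ be a monomial of degree at most two or the zero polynomial. Let $Q_1,Q_2\le\lambda^{2/3-3\gamma}$ be positive integers with $\lambda^\gamma Q_1Q_2=o(\lambda)$. For integers $0\le k_r\le Q_r/K$, $r=1,2$, put
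\begin{equation}\label{eq:mu}
\mu_k=2\pi\lambda^\gamma(k_1+Q_1k_2+Q_1Q_2k_3).
\end{equation}
Here $k_3$ is fixed as the least integer with $2\pi\lambda^\gamma Q_1Q_2k_3\ge\lambda$.

\begin{proposition}\label{prop:grating}
There is a program which, for every $k=(k_1,k_2)$, carries $D_\rho\varphi$ to
\[
D_\rho\big(\varphi\,e^{2\pi i(k_1\fp_1+k_2\fp_2)}\big)
\]
at frequency $\mu_k$.
\end{proposition}

\begin{proof}
Let $A=\lambda^{-1/3-2\gamma}$, $h=(2\mu A\rho^2)^{-1}$ and $K^m=\lambda^{2/3-3\gamma}$. The integer $m$ depends only on $\gamma$. We conjugate all operators by $D_\rho$, so that the kernel of $\cF_A$ becomes a multiple of $e^{-i\xi\cdot x/h}$.

\textbf{Atoms:} Let $0\le\chi_K\le1$ be supported in $[\frac1K,1-\frac1K]^d$, equal to one on $[\frac2K,1-\frac2K]^d$, and satisfy $|\partial^\nu\chi_K|\lesssim K^{|\nu|}$. For $2\le l\le m$, the \emph{atom} with digits $\iota_1,\dots,\iota_l\in\{1,\dots,K-2\}^d$ and momentum $\xi_0$ is
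\[
K^{ld/2}\chi_K\big(K^l(x-x_\iota)\big)e^{i\xi_0\cdot x/h},\qquad x_\iota=\sum_{s=1}^l\iota_sK^{-s}.
\]
It is supported in the cube of side $K^{-2}$ determined by $(\iota_1,\iota_2)$, at distance at least $K^{-3}$ from its boundary. Since $hK^{m+1}\le K^{-1}$, its image under $\cF_A$ is $O(\lambda^{-\infty})$ in $L^2$ outside $\{|\xi-\xi_0|_\infty\le\frac14\}$.

\textbf{Elementary operations:} Let $1\le R\lesssim1$. We use the following unitary operators.
\begin{itemize}
\item A \emph{kick} multiplies by $e^{iv\cdot x/h}$ on the cube $(\iota_1,\iota_2)$, where $v=v(\iota_1,\iota_2)=O(K^2)$.
\item A \emph{delay} multiplies by $e^{i\mu\tau}$ on that cube, where $\tau=\tau(\iota_1,\iota_2)=O(\lambda^{-\gamma})$.
\item A \emph{shift} multiplies the transform by $e^{-iv(\nu)\cdot\xi/h}$ on $\{|\xi-4R\nu|_\infty\le\frac32R\}$, where $\nu\in\{0,\dots,K^2\}^d$ and $v(\nu)=O(1)$. Up to $O(\lambda^{-\infty})$, it translates an atom with $|\xi_0-4R\nu|_\infty\le R$ by $v(\nu)$.
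\item The \emph{dilations} are $D_K=\cF_{A/K}^{-1}\cF_A$ and $D_{1/K}=\cF_{AK}^{-1}\cF_A$.
\end{itemize}
For kicks and delays, the phases are cut off smoothly within distance $\frac12K^{-3}$ of the boundaries of the cubes. For shifts, they are cut off in the gaps between the boxes.

Each operation consists of two steps of a program, with $W_j=0$ allowed. Indeed, all phases have the form $\mu W$ with $W$ independent of $\mu$. In the original variables the cutoffs and margins have size $\gtrsim K^{-7}\gg1/\sigma$, so $W\in S(\lambda^{-\gamma})$. Near the sets which carry the atoms or their transforms, $W$ is locally affine with gradient $O(A)$. These sets lie in $B(0,O(K^{-2}))$, and we take them as the $Z_j$. The inverse of each operation is an operation of the same kind.

\textbf{Reading two digits:} Consider atoms with $|\xi_0|_\infty\le R$. The following two statements hold up to unimodular constants and errors $O(\lambda^{-\infty})$.
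\begin{itemize}
\item Kick by $4R(K\iota_1+\iota_2)$, shift by $(\iota_2-\iota_1)(K^{-1}-K^{-2})$, and undo the kick on the new cube. This \emph{swap} exchanges the first two digits and keeps $\xi_0$.
\item If $l\ge3$, kick by $4R\iota_1$, shift by $-\iota_1/K$, and apply $D_K$. This \emph{fold} deletes the first digit and replaces $\xi_0$ by $(\xi_0+4R\iota_1)/K$. Afterwards we replace $R$ by $4R$.
\end{itemize}
Start with atoms with $m$ digits and momentum zero, and with $R=1$. Given $s<s'$, fold $s-1$ times, and then repeat a swap followed by a fold $s'-s-1$ times. The first two digits are now $(\iota_s,\iota_{s'})$, and $R\le4^m$. Apply a delay, and then undo the swaps and folds in reverse order. The delay acts on each atom as a scalar, so the unimodular constants cancel. Each atom returns to itself, multiplied by $e^{i\mu\tau(\iota_s,\iota_{s'})}$.

Doing this for all pairs, we obtain a program which multiplies each atom by $e^{i\mu\tau(\iota)}$, up to $O(\lambda^{-\infty})$. Here $\tau(\iota)$ is any sum, over the pairs $s<s'$, of functions of $(\iota_s,\iota_{s'})$ of size $O(\lambda^{-\gamma})$.

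\textbf{Choice of the delays:} The number $\fp_r(x_\iota)$ is a sum over $s<s'$ of functions of $(\iota_s,\iota_{s'})$ with values in $[0,1]$. Multiply each summand by $Q_r$, round down, and add. This gives integers $n_r(\iota)=Q_r\fp_r(x_\iota)+O(1)$. We choose
\[
\tau(\iota)=\lambda^{-\gamma}\Big(\frac{n_1(\iota)}{Q_1}+\frac{n_2(\iota)}{Q_1Q_2}\Big).
\]
By \eqref{eq:mu} and $k_r\le Q_r/K$ we have, modulo $\Z$,
\[
\frac{\mu_k\tau(\iota)}{2\pi}=\frac{k_1n_1}{Q_1}+\frac{k_2n_2}{Q_2}+\frac{k_1n_2}{Q_1Q_2}=k_1\fp_1(x_\iota)+k_2\fp_2(x_\iota)+O(1/K).
\]
Since $Q_r\le K^m$, the function $k_1\fp_1+k_2\fp_2$ varies by $O(1/K)$ on the support of an atom. The omitted digits and the margins of the atoms account for measure $O(m/K)$. Hence $\varphi=\sum_\iota\varphi(x_\iota)\chi_K(K^m(\cdot-x_\iota))+o(1)$ in $L^2$. The claim, including the concentration at every step, follows from linearity and unitarity.
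\end{proof}

\section{Main iterative argument: Proof of Proposition~\ref{prop:compression}}\label{section:Iteration}

We first fix a case in \eqref{eq:table}, a value of $\gamma$, and an open ball $X'\subseteq X$, and we construct $V$ on $X'$. Choose
\[
\begin{array}{lll}
\text{Case I:}&\fp_1=x,\ \fp_2=0,&\alpha_1=\alpha;\\
\text{Case II:}&\fp_1=x,\ \fp_2=x^2,&\alpha_1=\alpha,\ \alpha_2=\alpha^2;\\
\text{Case III:}&\fp_1,\fp_2\text{ the two coordinates},&\alpha_1=\alpha_2=\alpha.
\end{array}
\]
Let $Q_r=\lfloor c_0K\lambda\alpha_r\rfloor$, where $c_0>0$ is small and independent of $\gamma$. In Case I we put $Q_2=1$, so that $k_2=0$, and we omit the index $r=2$ below. The hypotheses of Proposition~\ref{prop:grating} hold. There are at most $N$ frequencies, and $0\le\mu_k-\lambda\lesssim\lambda^\gamma Q_1Q_2=o(B)$. In what follows $\mu=\mu_k$.

\subsection{Realizing the program}
Let $A_1=(\lambda\rho\alpha_0)^{-1}$, and let $u_0$ be $\cF_{A_1}^{-1}D_\rho\varphi$, computed with $\lambda$ in place of $\mu$. This is $D_{\alpha_0}$ applied to a fixed Schwartz function, and we cut it off smoothly to $B(0,2K\alpha_0)$. Since $\mu/\lambda\to1$, we have $\cF_{A_1}u_0\equiv D_\rho\varphi$. We place this step, with $W_1=0$, in front of the program of Proposition~\ref{prop:grating}. Let $(A_j,W_j,Z_j)_{j=1}^J$ be the result, and let $u_0,\dots,u_J$ be the corresponding functions.

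Each step is assigned its own part of the handle. Choose distinct points $x_1,\dots,x_J\in X'$, independent of $\lambda$, and put $x_0=-x_*$. Let $A'=\alpha/\rho$, which is admissible, and let $z_*$ be the point with outgoing coordinates $x=x_*$, $t=0$. Define
\[
\ell_j(w)=2A_{j+1}x_{j+1}\cdot w\quad(0\le j<J),\qquad\ell_J(w)=-\beta_{A'w}(z_*),
\]
and $a_j=e^{i\mu\ell_j}u_j(\cdot-x_j)$. Then
\[
\cF_{A_j}a_{j-1}(x)=e^{-2i\mu A_j(x-x_j)\cdot x_{j-1}}(\cF_{A_j}u_{j-1})(x-x_j),
\]
which is concentrated in $x_j+Z_j$. Using fixed cutoffs, choose $W\in C_c^\infty(X')\cap S(\lambda^{-\gamma})$ such that
\[
W(x)=W_j(x-x_j)+2A_j(x-x_j)\cdot x_{j-1}+\ell_j(x)\quad\text{near }x_j,\ 1\le j\le J.
\]
Then $(W,x_j+Z_j)$ is admissible and $a_j=e^{i\mu W}\cF_{A_j}a_{j-1}$. We set $V=W-\frac12c_\kappa|\nabla W|^2$ on $X'$. This function does not depend on $k$. By Lemmas~\ref{lem:tube} and~\ref{lem:handle},
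\begin{equation}\label{eq:chain}
U\big(T+\log\tfrac1{A_j}\big)\cP a_{j-1}\equiv\cP a_j,\qquad1\le j\le J.
\end{equation}

Since $(\mu-\lambda)A_1K\alpha_0\le\alpha_0^2K^5=o(1)$, we have $a_0\equiv e^{i\lambda\ell_0}u_0(\cdot-x_0)$. The latter function is independent of $k$ and satisfies the hypotheses of Lemma~\ref{lem:source}. That lemma provides $f$, and (a) holds for large $\lambda$.

At the other end,
\[
a_J\equiv a:=e^{i\mu\ell_J}D_\rho\big(\varphi\,e^{2\pi i(k_1\fp_1+k_2\fp_2)}\big)(\cdot-x_J).
\]
The gradient of the phase of $a$ is $2\mu A'(x_*+O(c_0)+o(1))$. If $c_0$ is small, non-stationary phase shows that $\cF_{A'}a$ is $O(\lambda^{-\infty})$ in $L^2$ outside $X$. Hence Lemma~\ref{lem:tube} applies with $Z=X$, and $\|a-a^\flat\|_2=O(\lambda^{-\infty})$. Combining it with Lemma~\ref{lem:source} and \eqref{eq:chain}, we obtain a time $\tau_*=O(\log\lambda)$ such that
\[
U(\tau_*)M_\mu(P)f\equiv\cP D_{A'}a.
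\]
Both sides have $\|H_\mu\,\cdot\,\|_2\le C+o(1)$. In particular, applying $\chi_0(H_\mu/K)$ changes the left side by $o(1)$. Thus (b) and (c) hold for
\[
m_k(s)=e^{-i\tau_*s}\chi_0(s/K)M_\mu\big(\sqrt{\mu^2+2\mu s}\big),
\]
with $v_k$ a suitable unimodular multiple of $\cP D_{A'}a$.

\subsection{Location of the final waves}
Let $z$ have outgoing coordinates $x\in X$ and $|t|\le\frac1{30}$. With $b=A'x_J+\alpha w$, we have
\[
|v_k(z)|=\Big(\frac{\mu\alpha}\pi\Big)^{d/2}\Big|\int e^{i\Phi(w)}e^{-d\beta_b(z)/2}\varphi(w)\,dw\Big|,
\]
where $\Phi=\mu(\beta_b(z)-\beta_b(z_*))+2\pi\sum_rk_r\fp_r(w)$. Put $\tilde q=q(t,x)-q(0,x_*)$. Since $\mu A'^3=o(1)$, \eqref{eq:busemann} shows that, up to a term independent of $w$ and an error $o(1)$,
\[
\Phi=-2\mu\alpha(x-x_*-A'\tilde qx_J)\cdot w+\mu\alpha^2\tilde q[w]+2\pi\sum_rk_r\fp_r(w).
\]
In Cases I and III we have $\mu\alpha^2=o(1)$, and we let $Y_r(z)$ be the components of $(x-x_*-A'\tilde qx_J)/\pi$. In Case II we define $Y_1$ in the same way and put $Y_2=-\tilde q/2\pi$. With the same proviso, in all cases
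\[
\Phi=2\pi\sum_r\big(k_r-\mu\alpha_rY_r(z)\big)\fp_r(w).
\]
Consequently $|v_k|\ge C^{-1}(\lambda\alpha)^{d/2}$ on
\[
E_k=\big\{z:\ x\in X,\ |t|\le\tfrac1{30},\ |k_r-\mu_k\alpha_rY_r(z)|\le\tfrac1{100}\text{ for all }r\big\}.
\]

In Cases I and III, the functions $Y_r$ and $t$ are coordinates near $z_*$, uniformly in $\lambda$. In Case II the same holds for $(Y_1,Y_2)$, because $q=e^{-2t}-x^2$. For small $c_0$ it follows that $|E_k|\ge C^{-1}\prod_r(\lambda\alpha_r)^{-1}$.

The sets $E_k$ are disjoint. To see this, let $r$ be the largest index with $k_r\ne k_r'$. By \eqref{eq:mu},
\[
k'_r|\mu_k-\mu_{k'}|\lesssim\lambda^\gamma Q_1Q_2|k_r-k_r'|=o(\lambda)|k_r-k'_r|.
\]
Hence $|k_r/\mu_k-k'_r/\mu_{k'}|\ge1/(2\lambda)$, while $|\alpha_rY_r-k_r/\mu_k|\le1/(100\lambda)$ on $E_k$. There are at least $\frac12\prod_rc_0\lambda\alpha_r$ indices $k$. This proves (d), with a constant independent of $\gamma$ and $X'$.

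\subsection{Passing to a single metric}
Choose balls $X_s$, $s\in\N$, with disjoint closures in a compact subset of $\operatorname{int}X$. Choose small $\gamma_s<1/(s+1)$ with $1/\gamma_s\in12\N$. Assign a case to each $s$ so that each case of dimension $n$ occurs infinitely often.

The construction above gives $V_s\in C_c^\infty(X_s)$ with $\|V_s\|_{C^s}\lesssim_s\lambda^{-\gamma_s+s\gamma_s^2}$. Take $\lambda=\lambda_s\ge s$ so large that this norm is at most $2^{-s}/(4\|\kappa\|_\infty)$, that $\max_k\|e_k\|_2\le1/s$, and that the other conclusions hold. This choice does not depend on the other functions $V_{s'}$: the approximate solutions of stage $s$ vanish where those change the metric, and we used only the unitarity of $U(\tau)$ to control the errors.

The sum $V=\sum_sV_s$ is smooth, and the conclusions of every stage hold for the corresponding metric. This proves Proposition~\ref{prop:compression}. \hfill$\Box$

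\section{From spectral cluster estimates to convergence}\label{section:Upper}

We prove Theorem~\ref{thm:main}(i). Since \eqref{eq:ae} holds for smooth $f$, it suffices to show that $\sup_{\lambda\ge1}|S^\delta_\lambda f|$ is of weak type $(p,p)$. Let $m(s)=(1-s^2)_+^\delta$, and let $\eta$ be an even bump function with small support which equals one near zero. Write $S_\lambda^\delta=L_\lambda^\delta+R_\lambda^\delta$, where
\[
L_\lambda^\delta=\frac1{2\pi}\int\eta(t)\lambda\hat m(\lambda t)\cos(tP)\,dt.
\]

\subsection{The contribution of long times}
For $l\ge1$ put
\[
R_l^*f=\sup_{l\le\lambda\le l+1}|R_\lambda^\delta f|,\qquad \epsilon_l=\|(1+|P-l|)^{-5}f\|_2.
\]
Away from zero, $\hat m(t)=\sum_\pm e^{\pm it}b_\pm(t)$, with symbols $b_\pm$ of order $-1-\delta$. Multiply $R^\delta_\lambda$ by a smooth cutoff to $\lambda\in[l,l+1]$ and take the Fourier transform in $\lambda$. After integrating by parts in $\lambda$ and $t$, we obtain on this interval
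\[
R_\lambda^\delta=\int e^{i\lambda r}c_l(r,P)\,dr,\qquad|c_l(r,s)|\lesssim l^{-\delta}(1+|r|)^{-1-\delta}(1+|s-l|)^{-6}\quad(s\ge0).
\]
Minkowski's inequality, and \eqref{eq:quasimode} with $R=1$, give
\begin{equation}\label{eq:window}
\|R_l^*f\|_2\lesssim l^{-\delta}\epsilon_l,\qquad\text{and for }n=2:\quad\|R_l^*f\|_6\lesssim l^{1/6-\delta}\epsilon_l.
\end{equation}

Let $\Lambda\ge1$ be dyadic. Let $E(N)$ be the least constant such that $(\sum_{l\in I}\epsilon_l^2)^{1/2}\le E(N)\|f\|_p$ for all $f$ and all sets $I$ of $N$ integers in $[\Lambda,2\Lambda)$. For $p=2$ we would have $E(N)\lesssim1$. By the dual of \eqref{eq:sogge},
\[
E(N)\lesssim N^{1/2}\Lambda^{n\theta-1/2}\quad\text{if }\theta\ge\tfrac1{n+1}.
\]
Interpolation gives $E(\Lambda)\lesssim\Lambda^{n\theta}$ for all $p$. For $n=2$ it also gives
\begin{equation}\label{eq:EN}
E(N)\lesssim\begin{cases}N^{3\theta/2}\Lambda^{\theta/2},&\theta\le\frac13,\\ N^{1/2}\Lambda^{2\theta-1/2},&\theta\ge\frac13.\end{cases}
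\end{equation}
We claim that
\begin{equation}\label{eq:dyadic}
\big\|\max_{\Lambda\le l<2\Lambda}R^*_lf\big\|_2\lesssim\Lambda^{\delta_n(p)-\delta}\log(2\Lambda)\,\|f\|_p.
\end{equation}
For $n=3$ it suffices to bound the maximum by the $\ell^2$-sum and to use \eqref{eq:window}.

For $n=2$, arrange the $\epsilon_l$ in decreasing order. For dyadic $N\le\Lambda$, let $I_N$ be the set of indices whose rank lies in $[N,2N)$. Then $\epsilon_l\le N^{-1/2}E(N)\|f\|_p$ on $I_N$. We bound the maximum over $I_N$ by the $\ell^2$-sum or by the $\ell^6$-sum. Since $M$ has finite volume, \eqref{eq:window} gives
\[
\big\|\max_{l\in I_N}R_l^*f\big\|_2\lesssim\Lambda^{-\delta}\min\{1,\Lambda^{1/6}N^{-1/3}\}E(N)\|f\|_p.
\]
After inserting \eqref{eq:EN}, the right side increases for $N\le\Lambda^{1/2}$ and is a power of $N$ afterwards. It is therefore largest at $N=\Lambda^{1/2}$ or at $N=\Lambda$. There the exponent of $\Lambda$ is $\max\{\frac54\theta,2\theta-\frac14\}-\delta$ and $2\theta-\frac16-\delta$, respectively. This proves \eqref{eq:dyadic}.

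Summing over $\Lambda$, we see that $\sup_{\lambda\ge1}|R_\lambda^\delta f|$ maps $L^p$ to $L^2$ when $\delta>\delta_n(p)$.

\subsection{The contribution of short times}
This part is classical. By the Hadamard parametrix (see \cite{Hoermander1969,Sogge1987} and \cite[Chapter~5]{Sogge2017}), the kernel of $L^\delta_\lambda$ satisfies
\[
|L_\lambda^\delta(x,y)|\lesssim1+\lambda^n\big(1+\lambda\operatorname{dist}(x,y)\big)^{-\frac{n+1}2-\operatorname{Re}\delta}.
\]
For $\operatorname{Re}\delta>\frac{n-1}2$, the function $\sup_{\lambda\ge1}|L^\delta_\lambda f|$ is therefore dominated by the Hardy--Littlewood maximal function.

For $\operatorname{Re}\delta>0$ this maximal operator is bounded on $L^2$. Indeed, $S^\delta_*$ is bounded by \cite[Chapter~VII, \S5]{SteinWeiss1971}, whose square function argument uses only the spectral theorem, and the remainder is bounded by the first estimate in \eqref{eq:window}. All these bounds hold for complex $\delta$ with at most exponential growth in $\operatorname{Im}\delta$. Stein's interpolation argument \cite{Stein1958} gives weak type $(p,p)$ for $\delta>(n-1)\theta$. Since $\delta_n(p)>(n-1)\theta$, the proof of Theorem~\ref{thm:main} is complete. \hfill$\Box$

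\begin{thebibliography}{99}

\bibitem{AlexopoulosLohoue1994}
G.~Alexopoulos and N.~Lohou\'e.
\newblock Riesz means on Lie groups and Riemannian manifolds of nonnegative curvature.
\newblock {\em Bull. Soc. Math. France}, 122:209--223, 1994.

\bibitem{BalazsVoros1989}
N.~L. Balazs and A.~Voros.
\newblock The quantized baker's transformation.
\newblock {\em Ann. Physics}, 190:1--31, 1989.

\bibitem{BonamiClerc1973}
A.~Bonami and J.-L. Clerc.
\newblock Sommes de Ces\`aro et multiplicateurs des d\'eveloppements en harmoniques sph\'eriques.
\newblock {\em Trans. Amer. Math. Soc.}, 183:223--263, 1973.

\bibitem{Bourgain1991}
J.~Bourgain.
\newblock $L^p$-estimates for oscillatory integrals in several variables.
\newblock {\em Geom. Funct. Anal.}, 1:321--374, 1991.

\bibitem{CLSY2020}
P.~Chen, S.~Lee, A.~Sikora, and L.~Yan.
\newblock Bounds on the maximal Bochner--Riesz means for elliptic operators.
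\newblock arXiv:1803.03369.

\bibitem{GanWu2024}
S.~Gan and S.~Wu.
\newblock A weighted decoupling inequality and its application to the maximal Bochner--Riesz problem.
\newblock arXiv:2403.05017.

\bibitem{GTS2007}
S.~Gonchenko, D.~Turaev, and L.~Shilnikov.
\newblock Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps.
\newblock {\em Nonlinearity}, 20:241--275, 2007.

\bibitem{GHI2019}
L.~Guth, J.~Hickman, and M.~Iliopoulou.
\newblock Sharp estimates for oscillatory integral operators via polynomial partitioning.
\newblock {\em Acta Math.}, 223:251--376, 2019.

\bibitem{Hoermander1968}
L.~H\"ormander.
\newblock The spectral function of an elliptic operator.
\newblock {\em Acta Math.}, 121:193--218, 1968.

\bibitem{Hoermander1969}
L.~H\"ormander.
\newblock On the Riesz means of spectral functions and eigenfunction expansions for elliptic differential operators.
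\newblock In {\em Some Recent Advances in the Basic Sciences, Vol.~2}, pages 155--202. Yeshiva Univ., New York, 1969.

\bibitem{LiWu2024}
X.~Li and S.~Wu.
\newblock On almost everywhere convergence of planar Bochner--Riesz means.
\newblock arXiv:2407.20887.

\bibitem{Michelson1898}
A.~A. Michelson.
\newblock The echelon spectroscope.
\newblock {\em Astrophys. J.}, 8:37--47, 1898.

\bibitem{MinicozziSogge1997}
W.~P. Minicozzi, II and C.~D. Sogge.
\newblock Negative results for Nikodym maximal functions and related oscillatory integrals in curved space.
\newblock {\em Math. Res. Lett.}, 4:221--237, 1997.

\bibitem{Moore1990}
C.~Moore.
\newblock Unpredictability and undecidability in dynamical systems.
\newblock {\em Phys. Rev. Lett.}, 64:2354--2357, 1990.

\bibitem{Schippa2021}
R.~Schippa.
\newblock Oscillatory integral operators with homogeneous phase functions.
\newblock arXiv:2109.14040.

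\bibitem{Sogge1987}
C.~D. Sogge.
\newblock On the convergence of Riesz means on compact manifolds.
\newblock {\em Ann. of Math. (2)}, 126:439--447, 1987.

\bibitem{Sogge1988}
C.~D. Sogge.
\newblock Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds.
\newblock {\em J. Funct. Anal.}, 77:123--138, 1988.

\bibitem{Sogge2017}
C.~D. Sogge.
\newblock {\em Fourier integrals in classical analysis}.
\newblock Cambridge University Press, second edition, 2017.

\bibitem{Stein1958}
E.~M. Stein.
\newblock Localization and summability of multiple Fourier series.
\newblock {\em Acta Math.}, 100:93--147, 1958.

\bibitem{SteinWeiss1971}
E.~M. Stein and G.~Weiss.
\newblock {\em Introduction to Fourier analysis on Euclidean spaces}.
\newblock Princeton University Press, 1971.

\bibitem{Tao1998}
T.~Tao.
\newblock The weak-type endpoint Bochner--Riesz conjecture and related topics.
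\newblock {\em Indiana Univ. Math. J.}, 47:1097--1124, 1998.

\bibitem{Tao2002}
T.~Tao.
\newblock On the maximal Bochner--Riesz conjecture in the plane for $p<2$.
\newblock {\em Trans. Amer. Math. Soc.}, 354:1947--1959, 2002.

\bibitem{Turaev2003}
D.~Turaev.
\newblock Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps.
\newblock {\em Nonlinearity}, 16:123--135, 2003.

\end{thebibliography}
\end{document}
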